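\documentclass[10pt,fleqn]{amsart}

\usepackage{amsmath,amssymb,latexsym}
\usepackage[mathscr]{eucal}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\numberwithin{equation}{section}

\newcommand{\dy}{\partial}
\newcommand{\ddt}[1]{\frac{{\rm d}{#1}}{{\rm d}{t}}}
\newcommand{\Zahl}{\mathbb{Z}}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\Comp}{\mathbb{C}}
\newcommand{\Tor}{\mathbb{T}}
\newcommand{\e}{{\rm e}}
\newcommand{\im}{{\rm i}}
\newcommand{\id}{{\rm id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vfi}{\varphi}

\newcommand{\ab}{\boldsymbol{a}}
\newcommand{\bb}{\boldsymbol{b}}
\newcommand{\eb}{\boldsymbol{e}}
\newcommand{\fb}{\boldsymbol{f}}
\newcommand{\mb}{\boldsymbol{m}}
\newcommand{\nb}{\boldsymbol{n}}
\newcommand{\rb}{\boldsymbol{r}}
\newcommand{\ub}{\boldsymbol{u}}
\newcommand{\vb}{\boldsymbol{v}}
\newcommand{\Fb}{\boldsymbol{F}}
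\newcommand{\Gb}{\boldsymbol{G}}
\newcommand{\Rb}{\boldsymbol{R}}
\newcommand{\Ub}{\boldsymbol{U}}
\newcommand{\Yb}{\boldsymbol{Y}}
\newcommand{\Zb}{\boldsymbol{Z}}
\newcommand{\chb}{\boldsymbol{\chi}}
\newcommand{\xib}{\boldsymbol{\xi}}
\newcommand{\gb}{\boldsymbol{\nabla}}
\newcommand{\sgb}{\boldsymbol{\nabla}^\perp}

\newcommand{\Dom}{\mathscr{M}}
\newcommand{\By}{\mathcal{B}}
\newcommand{\Dy}{\mathcal{D}}
\newcommand{\Ey}{\mathcal{E}}
\newcommand{\Gy}{\mathcal{G}}
\newcommand{\Ly}{\mathcal{L}}
\newcommand{\Ny}{\mathcal{N}}
\newcommand{\Uy}{\mathcal{U}}
\newcommand{\Js}{\mathsf{J}}
\newcommand{\Ps}{\mathsf{P}}
\newcommand{\Qs}{\mathsf{Q}}

\begin{document}

\title[Validity of the Semi-Geostrophic Equations]%
{Exponential Approximations and the Validity of the\\
Three-Dimensional Semi-Geostrophic Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Singular perturbation, exponential asymptotics, balance,
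semi-geostrophic equations, Boussinesq equations}
\subjclass[2020]{Primary: 35B25, 35Q86, 76U60}

\begin{abstract}
We derive the three-dimensional semi-geostrophic equations from the
inviscid rotating Boussinesq equations, in both of the classical scalings.
Let $\eps$ be the ratio of the inertial to the advective timescale.
Over an advective time independent of $\eps$, the two systems have solutions
that differ by $\mathcal{O}(\eps^2)$ for fronts in a channel, and by
$\mathcal{O}(\eps)$ for large-scale periodic flows.
The data need not be small, but they must be analytic (for fronts, only in
the along-front variable) and balanced to an exponential accuracy.
For fronts the accuracy required is $\exp(-c/\eps)$, and this order cannot
be relaxed.
The proof builds a slow approximate solution whose residual is small enough
to survive the growth of short-wave instabilities.
\end{abstract}

\maketitle


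\section{Introduction}\label{s:intro}

Our subject is the inviscid Boussinesq equations of a rotating stratified
fluid (henceforth BEs),
\begin{equation}\label{q:be}\begin{aligned}
   &\eps_1 Du - v + p_x = 0,
   &\qquad &D\rho - w = 0,\\
   &\eps_2 Dv + u + p_y = 0,
   &&\gb\cdot\ub = 0,\\
   &\eps^2 Dw + \rho + p_z = 0.
\end{aligned}\end{equation}
The velocity is $\ub=(u,v,w)$, the pressure is $p$, the total buoyancy is
$z-\rho$, and $D:=\dy_t+\ub\cdot\gb$.
The parameters satisfy $\eps_1\eps_2=\eps^2$, where $\eps$, the Lagrangian
Rossby number, is the ratio of the inertial to the advective timescale.
We have taken the reference buoyancy frequency equal to the Coriolis
parameter; any other fixed ratio merely puts a constant in front of $Dw$.
Without the term $\eps^2Dw$, \eqref{q:be} are the inviscid primitive
equations of the ocean.

The {\em semi-geostrophic equations\/} (SGEs) of Eliassen and Hoskins
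\cite{hoskins:75} are obtained by dropping that term and replacing the
advected momentum, but not the advecting velocity, by its geostrophic value:
\begin{equation}\label{q:sge}\begin{aligned}
   &\eps_1 Du^{\rm g} - v + v^{\rm g} = 0,
   &\qquad &D\rho - w = 0,\\
   &\eps_2 Dv^{\rm g} + u - u^{\rm g} = 0,
   &&\gb\cdot\ub = 0,\\
   &(u^{\rm g},v^{\rm g},\rho) = (-p_y,p_x,-p_z).
\end{aligned}\end{equation}
This approximation is traditionally made in one of two regimes,
\begin{equation}\label{q:regimes}
   \textrm{(F)}\quad \eps_1=\eps^2,\ \ \eps_2=1,
   \qquad\qquad
   \textrm{(L)}\quad \eps_1=\eps_2=\eps.
\end{equation}
The {\em frontal\/} regime (F) is that of Hoskins and Bretherton
\cite{hoskins-bretherton:72}: the flow varies slowly in $y$, and its Rossby
number across the front is of order one.
In the {\em large-scale\/} regime (L), the Rossby and Burger numbers are
both equal to $\eps$ (see \cite{cullen:book},\cite{ozden-oliver:21}).
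In either case density surfaces are displaced by distances comparable to
the depth, which puts the flow beyond quasi-geostrophic theory.

The parameters can be removed by passing to the {\em stretched variables\/}
\begin{equation}\label{q:stretch}
   (t',x',y',z') = \Bigl(\frac t\eps,\frac{x}{\sqrt{\eps_2}},
	\frac{y}{\sqrt{\eps_1}},z\Bigr),
   \qquad
   \ub' = (\sqrt{\eps_1}\,u,\sqrt{\eps_2}\,v,\eps w).
\end{equation}
With primes dropped and $\Js\ub:=(-v,u,0)$, the BEs and the SGEs become,
respectively,
\begin{align}
   &D\ub + \Js\ub + \rho\,\eb_3 + \gb p = 0,\qquad D\rho = w,\qquad
	\gb\cdot\ub=0; \label{q:be1}\\
   &\dy_t\gb p + (I+\gb^2p)\,\ub = \Js\gb p,\qquad \gb\cdot\ub=0.
	\label{q:sge1}
\end{align}
The {\em convexity principle\/} of Cullen and Purser \cite{cullen-purser:84}
asks that the matrix $I+\gb^2p$ in \eqref{q:sge1} be positive definite.

\medskip
Much is known about the SGEs themselves.
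Optimal transport provides global weak solutions
\cite{benamou-brenier:98},\cite{acdf:14}, and classical solutions exist
locally in time \cite{loeper:06},\cite{ccf:18}.
Far less is known about their relation to the fluid they are meant to
describe.
Brenier and Cullen \cite{brenier-cullen:09} derived them, by a relative
energy method, for flows that do not depend on $y$.
To our knowledge there has been no derivation in three dimensions.
(For the related planetary geostrophic approximation, see
\cite{budahazy-liu:26}.)

The situation is quite different for the quasi-geostrophic approximation,
which was justified by energy estimates in \cite{bourgeois-beale:94}.
Temam and Wirosoetisno \cite{temam-dw:ebal},\cite{temam-dw:lbal} went on to
show, for the viscous primitive equations, that it can be refined until the
error is of order $\exp(-c/\eps^{1/4})$.

Two things stand in the way in the semi-geostrophic case.
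First, the convexity principle does not make a three-dimensional flow stable.
In regime (F), disturbances with $y$-wavenumber of order $1/\eps$ can grow
like $\exp(ct/\eps)$, so no energy method can give estimates uniform in
$\eps$.
The same mechanism causes the hydrostatic limit to fail
\cite{grenier:99},\cite{bcze:24}.
Second, the usual remedy of working with analytic functions does not apply
directly.
The frequencies of the inertia--gravity waves are of order $1/\eps$ and
depend on the local state of the flow, hence on $y$.
One therefore expects any such wave to acquire a $y$-wavenumber of order
$t/\eps$, which would destroy uniform analyticity at once.

\medskip
The aim of this article is to prove that the SGEs are nevertheless valid in
three dimensions, in both regimes, for analytic data that are sufficiently
well balanced (Theorems~\ref{t:front} and~\ref{t:large}).
The idea is to construct an approximate solution, free of waves, whose
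residual is exponentially small {\em with the same power of $\eps$ as
appears in the growth rate of the instabilities\/}.
For a time of order one the residual then wins.
In quasi-geostrophic theory, exponential accuracy improves a limit that is
already known; here it is the means by which the limit is proved.
We also show that in regime (F) it cannot be dispensed with
(Proposition~\ref{t:sharp}).

\medskip
It remains to describe the domains.
Let $\Tor:=\Real/2\pi\Zahl$.
In regime (L) we take $\Dom=\Tor^3$ and, as in \cite{temam-dw:ebal}, model
rigid lids by the symmetry
\begin{equation}\label{q:sym}
   u,\ v,\ p \ \textrm{ even in } z,\qquad w,\ \rho \ \textrm{ odd in } z.
\end{equation}
In regime (F) we take the channel $\Dom=\{(x,z)\in\Omega,\ y\in\Tor\}$,
whose cross-section $\Omega$ is either
\begin{itemize}
\item[(a)] a bounded simply connected domain with real-analytic boundary, or
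\item[(b)] the strip $(0,1)\times\Tor$, with the symmetry \eqref{q:sym}.
\end{itemize}
Where \eqref{q:sym} is imposed, it is understood in all function spaces.
We call a vector field {\em admissible\/} if it is divergence-free and
tangent to the boundary.
We write $W=(\ub,\rho)$, denote the $H^s$ norm by $|\cdot|_s$, and use $c$
for positive constants that may change from line to line but never depend
on $\eps$.


\section{Analytic Norms and Statement of the Main Results}\label{s:norms}

Our approximate solutions will be power series in $t$ and Fourier series in
a variable $y\in\Tor^d$, with coefficients in a complex Banach space $E$,
\begin{equation}
   f(t,y) = \sum_{n\ge0}\sum_{k\in\Zahl^d} f_{nk}\,t^n\,\e^{\im k\cdot y}.
\end{equation}
For $\sigma,\tau\in(0,\frac12]$ and $j=0,1,\cdots$, let $\By^j(E)$ be the
Banach space with norm
\begin{equation}\label{q:norm}
   \|f\|_j := \sum_{n,k}\,(1+n+|k|)^j\,\omega_{nk}\,|f_{nk}|_E^{},
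   \qquad
   \omega_{nk} := \max_{0\le\theta\le1}\,(\theta\tau)^n\,
	\e^{(2-\theta)\sigma|k|}.
\end{equation}
The weight describes a strip of analyticity that narrows from $2\sigma$ to
$\sigma$ as $|t|$ increases to $\tau$.
In particular $\omega_{nk}\ge\tau^n\e^{\sigma|k|}$, so $f$ is holomorphic
and bounded by $\|f\|_0$ for $|t|<\tau$ and $|{\rm Im}\,y|<\sigma$.
We call $f$ {\em real\/} if it is real for real $(t,y)$.
We write $\dy_t^{-1}$ for $\int_0^t$ and, given $N\ge1$, we let $\Pi$ be the
projection onto the terms with $1+n+|k|\le N$.

With these norms a Cauchy--Kovalevskaya problem becomes an ordinary
contraction, thanks to the following properties.

\begin{lemma}\label{t:alg}
The constants below do not depend on $N$, and except in {\rm(iii)} they do
not depend on $\tau$.

\noindent{\rm(i)} A bounded multilinear map of coefficient spaces acts on
each $\By^j$ with no larger norm.
Moreover, $\|\dy_yf\|_j\le\|f\|_{j+1}$ and $\|\Pi f\|_{j+1}\le N\|f\|_j$.

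\noindent{\rm(ii)} $\|\dy_t^{-1}f\|_{j+1}\le c\,\tau\|f\|_j$ and
$\|\dy_tf\|_j\le c\,\tau^{-1}\|f\|_{j+1}$.

\noindent{\rm(iii)} For $|t|\le\tau/2$, $y$ real, and any derivative
$\dy^\alpha$ in $(t,y)$,
\begin{equation}\label{q:tail}
   |\dy^\alpha f|_E^{} \le c_\alpha\|f\|_0
   \qquad\textrm{and}\qquad
   |\dy^\alpha(1-\Pi)f|_E^{} \le c_\alpha\,\e^{-\sigma N/2}\,\|f\|_0.
\end{equation}

\noindent{\rm(iv)} The norms increase with $\sigma$ and $\tau$.
If $f\in\By^0$ for the parameters $(2\sigma,2\tau)$, then $f\in\By^j$ for
the parameters $(\sigma,\tau)$ and every $j$.

\noindent{\rm(v)} Let $\Gamma(y,\vfi)\in E'$ be periodic in $y$, and bounded
and holomorphic for $|{\rm Im}\,y|<3\sigma$ and $|\vfi|_E^{}<\eta$.
Then $f\mapsto\Gamma(y,f(t,y))$ is a bounded Lipschitz map from the ball of
radius $\eta/(2\e)$ in $\By^1(E)$ into $\By^1(E')$.
\end{lemma}

\begin{proof}
Both $\omega_{nk}$ and $1+n+|k|$ are submultiplicative in $(n,k)$, which
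gives the first claim in (i); the other two are immediate.

The maximum in \eqref{q:norm} is attained at
$\theta_n:=\min(1,n/(\sigma|k|))$, where $\theta_n:=1$ if $k=0$.
Hence $\tau\theta_n\,\omega_{nk}\le\omega_{n+1,k}\le
\tau\theta_{n+1}\,\omega_{nk}$.
For $n\ge1$ we have $\theta_n\ge\theta_{n+1}/2$, while
$\omega_{1k}=\tau\theta_1\e^{-\sigma\theta_1|k|}\omega_{0k}$ with
$\sigma\theta_1|k|\le1$.
So for every $n$,
\begin{equation}
   \frac{\tau}{\e}\,\omega_{nk}
   \le \frac{\max(n+1,\sigma|k|)}{n+1}\,\omega_{n+1,k}
   \le \tau\,\omega_{nk}\,,
\end{equation}
and these two inequalities are (ii).

For (iii), use $|t|^n\le2^{-n}\e^{-\sigma|k|}\omega_{nk}\le
\e^{-\sigma(n+|k|)}\omega_{nk}$.
For (iv), note that doubling $\sigma$ and $\tau$ multiplies $\omega_{nk}$ by
at least $2^n\e^{\sigma|k|}$.

For (v), write $\Gamma(y,\vfi)=\sum_l\Gamma_l(y)[\vfi,\cdots,\vfi]$ with
$\Gamma_l$ symmetric and $l$-linear.
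By Cauchy's inequality and polarisation, $\Gamma_l(y)$ has norm at most
$c\,(\e/\eta)^l$ throughout the strip.
Its $k$th Fourier coefficient is then at most
$c\,(\e/\eta)^l\e^{-3\sigma|k|}$.
Since $\omega_{0k}=\e^{2\sigma|k|}$, we get
$\|\Gamma_l\|_1\le c\,(\e/\eta)^l$, and we sum over $l$ using (i).
\end{proof}

Consider first regime (F).
Setting $\eps=0$ in either \eqref{q:be} or \eqref{q:sge} gives the
Hoskins--Bretherton system
\begin{equation}\label{q:hb}
   v = p_x,\qquad \rho = -p_z,\qquad Dv+u+p_y=0,\qquad D\rho=w,
\end{equation}
with $\ub$ admissible.
Its initial data are $(v_0,\rho_0)$.
They must be in thermal wind balance, meaning that the matrix
\begin{equation}\label{q:Hdef}
   H := \begin{pmatrix} 1+\dy_xv_0 & \dy_zv_0\\
	-\dy_x\rho_0 & 1-\dy_z\rho_0\end{pmatrix}
\end{equation}
is symmetric, and they must carry the same flux through every cross-section.
For small $\eps$, the convexity principle amounts to the positivity of $H$.

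\begin{theorem}\label{t:front}
Let $(v_0,\rho_0)$ be a real-analytic function of $y\in\Tor$ with values in
$H^9(\Omega)^2$.
Suppose that $H$ is symmetric and positive definite on $\overline\Dom$, and
that $\int_\Omega v_0\,{\rm d}x\,{\rm d}z$ does not depend on $y$.
Then there exist $T,\gamma,\eps_0,C>0$, and a solution $W^0$ of \eqref{q:hb}
on $[0,T]$ with these data, such that the following hold in regime {\rm(F)}
for $0<\eps\le\eps_0$ and $t\in[0,T]$.

\smallskip\noindent{\rm(i)} There is a flow $W^*=(\ub^*,\rho^*)$, depending
on $\eps$, with $\ub^*$ admissible and
\begin{equation}\label{q:slow}
   |W^*(t)-W^0(t)|_3 \le C\eps^2,\qquad
   \bigl|(\dy_t+\ub^*\cdot\gb)^nW^*\bigr|_{L^\infty} \le C^{n+1}n!
	\quad(n\ge0).
\end{equation}
For any initial data with $\ub(0)$ admissible and
\begin{equation}\label{q:idhypo}
   |W(0)-W^*(0)|_3 \le \exp(-2\gamma/\eps),
\end{equation}
the BEs \eqref{q:be} have a unique solution $W\in L^\infty(0,T;H^3)$, and
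\begin{equation}\label{q:mainbd}
   |W(t)-W^*(t)|_3 \le \exp(-\gamma/\eps).
\end{equation}

\noindent{\rm(ii)} The SGEs \eqref{q:sge} have a solution
$W^{\rm sg}\in L^\infty(0,T;H^3)$ which obeys the convexity principle, and
every solution $W$ in {\rm(i)} satisfies
\begin{equation}\label{q:sgbd}
   |W(t)-W^{\rm sg}(t)|_3 \le C\eps^2.
\end{equation}
\end{theorem}

For regime (L), let $\vb=(u,v)$, $\vb^\perp=(-v,u)$,
$\gb_2=(\dy_x,\dy_y)$, $\sgb=(-\dy_y,\dy_x)$ and
$\Delta_2=\gb_2\cdot\gb_2$, and let an overbar denote the average over $z$.
The limit system is now
\begin{equation}\label{q:ls}\begin{aligned}
   &\vb=\sgb p,\qquad w=0,\qquad \rho=-p_z,\\
   &\dy_t\rho+\vb\cdot\gb_2\rho=0,\qquad
   \dy_t\Delta_2\bar p + \overline{\vb\cdot\gb_2\Delta_2p}=0.
\end{aligned}\end{equation}

\begin{theorem}\label{t:large}
Let $p_0$ be real-analytic on $\Tor^3$ and even in $z$, with
$1+\dy_{zz}p_0>0$.
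Then there exist $T,\gamma,\eps_0,C>0$, and a solution $W^0$ of \eqref{q:ls}
on $[0,T]$ with initial pressure $p_0$, such that statements {\rm(i)} and
{\rm(ii)} of Theorem~\ref{t:front} hold in regime {\rm(L)}, with $C\eps^2$
replaced by $C\eps$ and $\gamma/\eps$ by $\gamma/\sqrt\eps$.
The initial pressure of $W^{\rm sg}$ is $p_0$.
\end{theorem}

The next statement shows that the right-hand side of \eqref{q:idhypo} cannot
be replaced by $\exp(-o(1/\eps))$, let alone by a power of $\eps$, however
short the time $T$.
It is an application of Grenier's method
\cite{grenier:99},\cite{grenier:00}.

\begin{proposition}\label{t:sharp}
Let $\Omega=(0,1)\times\Tor$, $v_0=\frac1{10}\sin2\pi x$ and $\rho_0=0$.
These data satisfy the hypotheses of Theorem~\ref{t:front}, and $W^*=W^0$ is
steady.
There exist $\gamma_1,C_1,C_2>0$ such that, whenever $T>0$ and $1/\eps$ is
an integer, the BEs in regime {\rm(F)} have a smooth solution with
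\begin{equation}
   |W(0)-W^0|_3 \le C_1\,\eps^{-4}\exp(-\gamma_1T/\eps)
   \qquad\textrm{and}\qquad
   |v(T)-v_0|_0 \ge C_2.
\end{equation}
\end{proposition}

\medskip\noindent{\bf Remarks.}

\noindent{\bf 1.} Theorem~\ref{t:front} asks for only finitely many
derivatives across the front, and in case (a) the density may vary along the
whole boundary.
Finitely many derivatives in $y$ are not to be expected to suffice: for
flows independent of $z$, \eqref{q:hb} reduces to the hydrostatic Euler
equations, which are ill-posed in Sobolev spaces
\cite{renardy:09},\cite{hankwan-nguyen:16}.

\noindent{\bf 2.} As in \cite{temam-dw:ebal}, the flow has to be
initialised: $W^*(0)$ is close to $W^0(0)$ but in general differs from it.
We do not know whether the conclusions hold for the solution with
$W(0)=W^0(0)$.
The time $T$ is independent of $\eps$, but we do not claim that it reaches
the lifespan of $W^0$.

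\noindent{\bf 3.} The construction of $W^*$ works equally well for the
hydrostatic primitive equations.
The passage from $W^*$ to an exact solution uses the term $\eps^2Dw$, and we
prove it only for \eqref{q:be}.

\noindent{\bf 4.} The side walls in Theorem~\ref{t:front} appear to matter.
If the flow is periodic in $x$ with zero total momentum, the averages over a
cross-section satisfy $\dy_t\langle u\rangle+\dy_y\langle uv\rangle=0$ for
the BEs, but
$\dy_t\langle u^{\rm g}\rangle+\dy_y\langle u^{\rm g}v\rangle=0$ for the
SGEs.
In regime (F), $u-u^{\rm g}$ is of order one, so we do not expect
\eqref{q:sgbd} to hold in a periodic box.


\section{Proof of Theorem~\ref{t:front}}\label{s:front}

The device of truncating at an $\eps$-dependent order and controlling the
tail by analyticity is taken from \cite{matthies:01} and
\cite{temam-dw:ebal}.
Here we truncate in time as well, which replaces the usual order-by-order
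iteration by a single contraction.
Analytic data were used in \cite{dull-schneider:09} to justify modulation
equations regardless of their stability.
Our coordinates are the semi-Lagrangian ones of hydrostatic theory (see
\cite{brenier:99}), and they exploit the fact that particle paths in an
ideal fluid are analytic even when the flow is not
\cite{serfati:95},\cite{cvw:15}.

\medskip\noindent The argument is organised as follows.

\medskip\noindent * All three systems can be written, with an along-front
momentum $m$ and $\ub$ admissible, as
\begin{equation}\label{q:forced}\begin{aligned}
   &v = m+r_0,\qquad p_x = m-r_1,\qquad p_z = -\rho-r_2,\\
   &Dm+u+p_y=0,\qquad D\rho=w.
\end{aligned}\end{equation}
The limit system \eqref{q:hb} has $r:=(r_0,r_1,r_2)=0$, while
\begin{equation}\label{q:closure}\begin{aligned}
   &r = \eps^2\,(0,D^2x,D^2z) &&\textrm{for the BEs},\\
   &r = \eps^2\,(D^2(x+m),0,0) &&\textrm{for the SGEs}.
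\end{aligned}\end{equation}
For the second line, note that $m=v^{\rm g}$ and $D(x+m)=u^{\rm g}$.

\medskip\noindent * We solve \eqref{q:forced} for a given small $r$.
In each cross-section, the positions of the particles are determined by their
absolute momentum $x+m$ and buoyancy $z-\rho$ (\S\ref{s:static}).
What remains is a first-order system in $(t,y)$ (\S\ref{s:ck}).

\medskip\noindent * We then impose \eqref{q:closure} truncated at
$N\sim1/\eps$, which leaves a residual of size $\exp(-c/\eps)$
(\S\ref{s:res}).

\medskip\noindent * Perturbations grow no faster than $\exp(c't/\eps)$, so
exact solutions stay close for $t<c/c'$ (\S\ref{s:gron}).

\subsection{Balance in a Cross-section}\label{s:static}

Points of $\Omega$, when used as particle labels, are denoted by
$a=(a_1,a_2)$, and $\dy_1$, $\dy_2$, $\gb_a$ are derivatives in $a$.
Put $\Yb^0(y):=\id+(v_0,-\rho_0)(\cdot,y)$, so that $\dy_jY^0_i=H_{ij}$.
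In case (b), the vector fields $\chb-\id$ and $\Yb-\id$ below are periodic,
with even first and odd second component, and $h$ and $\Psi$ are even.
Let $E:=H^6(\Omega)^2\times H^5(\Omega)$.

\begin{lemma}\label{t:static}
There exist $\sigma_0,\eta_0>0$ and a bounded holomorphic map
\begin{equation*}
   (y,\vfi)\mapsto(\chb-\id,\Psi,\kappa)\in
	H^6(\Omega)^2\times H^6(\Omega)\times\Comp,
\end{equation*}
periodic in $y$ and defined for $|{\rm Im}\,y|<\sigma_0$ and
$|\vfi|_E^{}<\eta_0$, with the following properties.
Writing $\vfi=(\Yb-\Yb^0(y),h-1)$ and $A:=\gb_a\chb$, we have
\begin{equation}\label{q:static}
   \gb_a\Psi = A^{\rm T}(\Yb-\chb)
   \qquad\textrm{and}\qquad
   \det A = h+\kappa.
\end{equation}
If $\vfi=0$, then $\chb=\id$.
If $y$ and $\vfi$ are real, then so is the image, and $\chb$ is a
diffeomorphism of $\overline\Omega$ with $|A-I|\le\frac12$.
\end{lemma}

\begin{proof}
Let $\mathsf{d}$ be the signed distance to $\dy\Omega$, which is
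real-analytic near $\dy\Omega$, and let $\nb=\gb\mathsf{d}$.
We solve for $(\chb,\kappa)$ the equations
\begin{equation}\label{q:ift}
   {\textstyle\sum_i}\,(\dy_1Y_i\,\dy_2\chi_i-\dy_2Y_i\,\dy_1\chi_i)=0,\qquad
   \det A-h-\kappa=0,\qquad
   \mathsf{d}\circ\chb\,|_{\dy\Omega}^{}=0.
\end{equation}
The left-hand sides take values in
$H^5(\Omega)\times H^5(\Omega)\times H^{11/2}(\dy\Omega)$.
They are holomorphic in $(y,\vfi,\chb,\kappa)$ for $\chb$ near $\id$, because
these spaces are algebras; for the third, expand $\mathsf{d}$ in its Taylor
series about the points of $\dy\Omega$.
Since $H$ is symmetric, $(\chb,\kappa)=(\id,0)$ is a solution when $\vfi=0$.
The derivative there with respect to $(\chb,\kappa)$ is
\begin{equation}\label{q:lin}
   (\xib,\kappa)\mapsto
   \Bigl({\textstyle\sum_i}\,(H_{i1}\dy_2\xi_i-H_{i2}\dy_1\xi_i),\
	\gb_a\cdot\xib-\kappa,\ \xib\cdot\nb\Bigr).
\end{equation}

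We claim that this is an isomorphism for real $y$.
Given its value, the divergence theorem fixes $\kappa$, and a Neumann problem
gives a gradient field in $H^6$ with the required divergence and normal
component.
The rest of $\xib$ is divergence-free and tangent to $\dy\Omega$, so it
equals $(\dy_2\psi,-\dy_1\psi)$ with $\psi=0$ on $\dy\Omega$ (in case (b),
because $\psi$ is odd).
The first component of \eqref{q:lin} then prescribes
\begin{equation}
   H_{22}\,\dy_1^2\psi - 2H_{12}\,\dy_1\dy_2\psi + H_{11}\,\dy_2^2\psi
	\in H^5(\Omega).
\end{equation}
This is the Sawyer--Eliassen equation.
It is elliptic since $H>0$, and its coefficients lie in $H^8\subset C^6$, so
the Dirichlet problem has a unique solution $\psi\in H^7$.
The claim follows.

By compactness of $\Tor$, the inverse of \eqref{q:lin} is uniformly bounded
in a strip $|{\rm Im}\,y|<\sigma_0$.
The holomorphic implicit function theorem now gives $(\chb,\kappa)$ with a
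uniform $\eta_0$, and real arguments give real values by uniqueness.
The first equation in \eqref{q:ift} says that $A^{\rm T}\Yb$ is curl-free.
So is $A^{\rm T}\chb=\gb_a|\chb|^2/2$.
Hence $A^{\rm T}(\Yb-\chb)\in H^5$ is the gradient of a unique
$\Psi\in H^6$ of zero mean (in case (b), by parity), which depends on it
linearly and boundedly.
Finally, if $\eta_0$ is small enough, a real $\chb$ is $C^1$-close to the
identity and maps $\dy\Omega$ into itself, so it is a diffeomorphism of
$\overline\Omega$.
\end{proof}

\subsection{Construction of the Slow Flow}\label{s:ck}

We use the spaces $\By^j$ with $d=1$ and
$\sigma=\min(\sigma_0/6,1/4)$; the parameter $\tau\le1/4$ will be chosen
shortly.
All elements are taken to be real.
Let $\eta_1:=\eta_0/(4\e)$ and let $r=(r_0,\rb)\in\By^1(H^6(\Omega)^3)$ be
given, with $\|r\|_1\le\eta_1$.
Our unknown is $\vfi=(\Zb-\Yb^0,h-1)\in\By^1(E)$, with
$\|\vfi\|_1\le\eta_1$.

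Let $(\chb,\Psi,\kappa)$ be given by Lemma~\ref{t:static} applied to
$\Yb:=\Zb-\rb$ and $h$.
With $\Ps_y$ the projection that removes the $y$-average, define
\begin{equation}\label{q:Vdef}
   \beta(t,y) := -\frac1{|\Omega|}\,\Ps_y\!\int_\Omega(Z_1-\chi_1+r_0)
	\det A\;{\rm d}a,
   \qquad
   V := Z_1+\beta-\chi_1+r_0.
\end{equation}
The role of $\beta$ is to keep the flux along the channel independent of $y$.
We solve
\begin{equation}\label{q:ck}\begin{aligned}
   &\dy_tZ_1 = -V\dy_yZ_1 - \dy_y\Psi + (\Yb-\chb)\cdot\dy_y\chb
	- (\chi_1+V)\,\dy_y\beta,\\
   &\dy_tZ_2 = -V\dy_yZ_2,\\
   &\dy_th = -\dy_y(V\det A),
\end{aligned}\end{equation}
with $\vfi=0$ at $t=0$.

By Lemma~\ref{t:alg}(i) and (v), the map
$(\vfi,r)\mapsto(\chb-\id,\Psi,\beta,V)$ is bounded and Lipschitz into
$\By^1$.
The right-hand side $\Gy(\vfi,r)$ of \eqref{q:ck} is therefore bounded and
Lipschitz into $\By^0(E)$, with constants independent of $\tau$.
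Note that no derivative in $a$ is lost.
By Lemma~\ref{t:alg}(ii), $\vfi\mapsto\dy_t^{-1}\Gy(\vfi,r)$ is a contraction
of the ball $\|\vfi\|_1\le\eta_1$ when $\tau$ is small, and its fixed point
is a Lipschitz function of $r$.

We now fix $\tau$ so small that this holds both for $(\sigma,\tau)$ and for
$(2\sigma,2\tau)$; constants may depend on $\tau$ from here on.
When $r=0$, the two fixed points coincide by uniqueness, and
Lemma~\ref{t:alg}(iv) shows that
\begin{equation}\label{q:extra}
   \vfi,\ \chb-\id,\ \beta,\ V\in\By^j \ \textrm{ for every } j
	\qquad\textrm{if } r=0.
\end{equation}

\medskip
Let us check that we have solved \eqref{q:forced}.
For real $(t,y)$, $\chb$ is a diffeomorphism of $\overline\Omega$, so
$\int_\Omega\det A=|\Omega|$.
By \eqref{q:Vdef}, $\int_\Omega V\det A$ is then independent of $y$, and
(\ref{q:ck}c) gives $\int_\Omega h=|\Omega|$ for all $t$.
It follows from \eqref{q:static} that $\kappa=0$, whence
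\begin{equation}\label{q:mass}
   h=\det A \qquad\textrm{and}\qquad \dy_th+\dy_y(Vh)=0.
\end{equation}

Write $f\simeq F$ when $f(t,\chi_1,y,\chi_2)=F(t,a,y)$, put
$\Dy:=\dy_t+V\dy_y$, and define the Eulerian fields by
\begin{equation}\label{q:euler}\begin{aligned}
   &(u,w)\simeq\Dy\chb,\qquad v\simeq V,\qquad
   m\simeq Z_1+\beta-\chi_1,\qquad \rho\simeq\chi_2-Z_2,\\
   &p\simeq\Psi+\beta\chi_1-\dy_y^{-1}\dy_t\beta.
\end{aligned}\end{equation}
The last term is periodic because $\beta$ has zero $y$-average.
If $f\simeq F$, the chain rule gives
\begin{equation}\label{q:chain}
   Df\simeq\Dy F,\qquad (f_x,f_z)\simeq A^{-\rm T}\gb_aF,\qquad
   f_y\simeq\dy_yF-\dy_y\chb\cdot A^{-\rm T}\gb_aF.
\end{equation}
Together with \eqref{q:static}, this yields
\begin{equation}\label{q:gradp}\begin{aligned}
   &(p_x,p_z)\simeq\Yb-\chb+\beta\eb_1,\\
   &p_y\simeq\dy_y\Psi-(\Yb-\chb)\cdot\dy_y\chb+\chi_1\dy_y\beta-\dy_t\beta.
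\end{aligned}\end{equation}
The first line and \eqref{q:Vdef} give the first three equations in
\eqref{q:forced}.
By the second line, (\ref{q:ck}a) reads $-p_y\simeq\Dy(Z_1+\beta)$, that is,
$D(x+m)+p_y=0$.
Equation (\ref{q:ck}b) reads $D(z-\rho)=0$.

Applying $\Dy$ to $\mathsf{d}\circ\chb=0$ shows that $\ub$ is tangent to the
boundary.
Finally, from $\Dy A=\gb_a\Dy\chb-\dy_y\chb\otimes\gb_aV$ and
\eqref{q:chain} we find
\begin{equation}
   \gb\cdot\ub\simeq{\rm tr}\,(\Dy A\,A^{-1})+\dy_yV
	= h^{-1}\Dy h+\dy_yV,
\end{equation}
which vanishes by \eqref{q:mass}.

For $r=0$ we obtain a solution $W^0$ of \eqref{q:hb}.
At $t=0$ it has $\chb=\id$, and $\beta=0$ by the hypothesis on the flux, so
it takes the data $(v_0,\rho_0)$.

\subsection{Local Error Bounds}\label{s:res}

In the present coordinates, \eqref{q:closure} reads $r=\eps^2\Dy^2\Xi$, where
\begin{equation}
   \Xi := (0,\chb-\id)\ \textrm{ for the BEs},\qquad
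   \Xi := (Z_1+\beta,0,0)\ \textrm{ for the SGEs}.
\end{equation}
This relation loses two derivatives, so we solve instead
\begin{equation}\label{q:fix}
   r = \Theta(r) := \eps^2\,\Pi\,\Dy\,\Pi\,\Dy\,\Xi.
\end{equation}
Both $\Xi$ and the coefficient $V$ of $\Dy$ are bounded Lipschitz functions
of $r$ in $\By^1$.
By Lemma~\ref{t:alg}, $\Dy$ maps $\By^1$ boundedly into $\By^0$, and $\Pi$
maps $\By^0$ into $\By^1$ with norm at most $N$.
Hence, on the ball of radius $\eta_1$,
\begin{equation}
   \|\Theta(r)\|_1\le c\,\eps^2N^2
   \qquad\textrm{and}\qquad
   \|\Theta(r)-\Theta(r')\|_1\le c\,\eps^2N^2\,\|r-r'\|_1.
\end{equation}
We take $N=c_0/\eps$, with $c_0$ so small that $\Theta$ maps this ball into
itself with Lipschitz constant $1/2$.
By \eqref{q:extra}, and since $\Pi$ has norm one on each $\By^j$, the fixed
point satisfies
\begin{equation}\label{q:rsmall}
   \|r\|_1\le2\,\|\Theta(0)\|_1\le c\,\eps^2\,\bigl\|\Xi|_{r=0}^{}\bigr\|_3
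	\le c\,\eps^2.
\end{equation}
The amount by which it fails to satisfy \eqref{q:closure} is
\begin{equation}\label{q:resid}
   \eps^2\Dy^2\Xi-r = \eps^2\,\Dy(1-\Pi)\Dy\Xi
	+ \eps^2\,(1-\Pi)\Dy\,\Pi\,\Dy\Xi.
\end{equation}
Here $\|\Dy\Xi\|_0\le c$ and $\|\Dy\,\Pi\,\Dy\Xi\|_0\le cN$.
Put $\gamma:=c_0\sigma/4$.
By \eqref{q:tail}, the residual \eqref{q:resid} and each of its
$(t,y)$-derivatives is bounded in $H^6(\Omega)$ by $c\exp(-2\gamma/\eps)$
for $0\le t\le\tau/2$.

\medskip
Let $W^*$ and $p^*$ be the Eulerian fields \eqref{q:euler} that correspond
to this $r$, and let $\Rb$ be the Eulerian form of \eqref{q:resid}.
There is one such triple for the BEs, which provides the $W^*$ of the
theorem, and one for the SGEs.
Since $H^6(\Omega)\subset C^4(\overline\Omega)$ and $|A-I|\le\frac12$, the
change of variables and its inverse are bounded in $C^4$ uniformly in $\eps$.
Using \eqref{q:gradp} for the pressure, we have on
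$[0,\tau/2]\times\overline\Dom$, in both cases,
\begin{equation}\label{q:approx}
   |W^*|_{C^4}^{}+|\gb p^*|_{C^4}^{}\le c,\qquad
   |\Rb|_{C^4}^{}\le c\,\e^{-2\gamma/\eps},\qquad
   |W^*-W^0|_{C^3}^{}\le c\,\eps^2.
\end{equation}
For the last bound, \eqref{q:rsmall} shows that the Lagrangian fields and
the maps $\chb$ differ from those for $r=0$ by $\mathcal{O}(\eps^2)$ in
$C^4$, and comparing the compositions costs one derivative.

The Lagrangian form $F$ of $W^*$ and the coefficient $V$ are holomorphic and
uniformly bounded for $|t|<\tau$ and $|{\rm Im}\,y|<\sigma$.
Cauchy's inequality on $n$ nested domains gives $|\Dy^nF|\le c\,(cn)^n$ for
$|t|\le\tau/2$ and real $y$.
This completes the proof of \eqref{q:slow}.

\subsection{Long-time Error Bounds}\label{s:gron}

Throughout this subsection we use the stretched variables \eqref{q:stretch}
and drop the primes.
The time interval is now $[0,T/\eps]$ and the channel has length
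$2\pi/\eps$.
The first two bounds in \eqref{q:approx} remain true, and Sobolev norms
change by at most a fixed power of $\eps$.
We keep the name $\Rb$ for the residual in the first equation of
\eqref{q:be1} or \eqref{q:sge1}; up to order and sign, its components are
those above.
The embedding, product and elliptic estimates used below are local in $y$,
so their constants do not depend on the length of the channel.

Let $\Ps$ be the $L^2$-orthogonal projection onto admissible fields, and let
$\Qs=1-\Ps$ be the projection onto gradients.
We recall (see \cite{bourguignon-brezis:74}) that
\begin{equation}\label{q:divcurl}
   |\fb|_3\le c\,\bigl(|\fb|_0+|\gb\cdot\fb|_2+|\gb\times\fb|_2
	+|\fb\cdot\nb|_{H^{5/2}(\dy\Dom)}^{}\bigr)
\end{equation}
whenever the right-hand side is finite.
In particular $\Ps$ and $\Qs$ are bounded on $H^3$.
If $\ab$ and $\bb$ are admissible, $\Gb$ is a gradient, and $[\ab]$ stands
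for either $|\ab|_3$ or $|\ab|_{C^3}$, then
\begin{equation}\label{q:comm}\begin{aligned}
   &|\Qs(\ab\cdot\gb\bb)|_3\le c\,[\ab]\,|\bb|_3,
   &\qquad&|\Qs(\ab\cdot\gb\bb)|_0\le c\,[\ab]\,|\bb|_0,\\
   &|\Ps(\ab\cdot\gb\Gb)|_3\le c\,[\ab]\,|\Gb|_3,
   &&|\Ps(\ab\cdot\gb\Gb)|_0\le c\,[\ab]\,|\Gb|_0.
\end{aligned}\end{equation}
The $H^3$ bounds follow from \eqref{q:divcurl}, because
$\gb\cdot(\ab\cdot\gb\bb)$ and $\gb\times(\ab\cdot\gb\Gb)$ contain only first
derivatives and $(\ab\cdot\gb\bb)\cdot\nb=-\bb\cdot(\ab\cdot\gb\nb)$ on the
boundary.
The $L^2$ bounds hold because $\ab\cdot\gb\bb-\bb\cdot\gb\ab$ is admissible
and $\ab\cdot\gb\Gb=\gb(\ab\cdot\Gb)-(\gb\ab)^{\rm T}\Gb$.

Both systems will be put in the form covered by the next lemma.
The parameter $\lambda$ equals one here, and will be small in
Section~\ref{s:large}.

\begin{lemma}\label{t:transport}
Let $0<\eta\le1$, $0<\lambda\le1$ and $R\ge0$, and let $\ub^*(t)$ be
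admissible with $|\ub^*|_{C^3}\le K\lambda$.
For $|X|_3\le\eta$, let $\Uy(t,X)$ and $\Ny(t,X)$ be continuous in $t$ and
Lipschitz in $X$ with respect to the $L^2$ norm, with $\Uy$ admissible and
\begin{equation}\label{q:UN}
   |\Uy(t,X)|_3\le K\lambda,\qquad |\Ny(t,X)|_3\le K\lambda\,(|X|_3+R).
\end{equation}
Then there is a $c_1=c_1(K)$ such that the equation
$\dy_tX+(\ub^*+\Uy)\cdot\gb X=\Ny$ has a solution satisfying
\begin{equation}\label{q:growth}
   |X(t)|_3\le(|X(0)|_3+R)\,\e^{c_1\lambda t}
\end{equation}
for as long as the right-hand side does not exceed $\eta$.
\end{lemma}

\begin{proof}
Starting from $X^0=0$, solve the linear transport equations
\begin{equation*}
   \dy_tX^{l+1}+(\ub^*+\Uy(X^l))\cdot\gb X^{l+1}=\Ny(X^l),\qquad
   X^{l+1}(0)=X(0).
\end{equation*}
The velocity is admissible, so the usual commutator estimate gives
\begin{equation*}
   \ddt{}|X^{l+1}|_3\le cK\lambda\,|X^{l+1}|_3+K\lambda\,(|X^l|_3+R).
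\end{equation*}
By induction, every iterate satisfies \eqref{q:growth} with $c_1=(c+2)K$.
We also have
$\frac{\rm d}{{\rm d}t}|X^{l+1}-X^l|_0\le c\,|X^l-X^{l-1}|_0$.
The iterates therefore converge in $L^2$, hence in $C^1$ by interpolation,
and their limit is the desired solution.
\end{proof}

\noindent{\em The BEs.}
We look for $W=W^*+X$ with $X=(\Ub,\vartheta)$.
Put $\Uy:=\Ps\Ub$, $\ub:=\ub^*+\Uy$ and
\begin{equation}\begin{aligned}
   &\Fb := \Uy\cdot\gb\ub^*+\Js\,\Uy+\vartheta\,\eb_3+\Rb,\\
   &\Ny := \bigl(\Qs(\ub\cdot\gb\Uy)-\Ps\Fb,\ \
	\Uy\cdot(\eb_3-\gb\rho^*)\bigr).
\end{aligned}\end{equation}
By \eqref{q:approx} and \eqref{q:comm}, Lemma~\ref{t:transport} applies with
$\lambda=\eta=1$ and $R=\sup_t|\Rb|_3$.
Applying $\Qs$ to the equation for $\Ub$ gives
$\dy_t\Qs\Ub+\Qs(\ub\cdot\gb\Qs\Ub)=0$.
So $|\Qs\Ub|_0$ is constant, and it vanishes initially.
Thus $\Ub=\Uy$, the field $\dy_t\Ub+\ub\cdot\gb\Ub+\Fb$ is a gradient, and
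$W$ solves \eqref{q:be1}.
Uniqueness follows from the standard $L^2$ estimate.

Under the hypothesis \eqref{q:idhypo}, $|X(0)|_3+R$ is at most
$c\,\e^{-2\gamma/\eps}$ times a power of $1/\eps$.
We choose $T\le\tau/2$ with $c_1T\le\gamma/2$.
For small $\eps$, \eqref{q:growth} then holds on all of $[0,T/\eps]$, and
returning to the original variables gives \eqref{q:mainbd}.
This proves (i).

\medskip\noindent{\em The SGEs.}
Let $(W^*,p^*)$ now be the approximate solution of the SGEs, and let
$S:=I+\gb^2p^*$, which is bounded in $C^3$.
The $(x,z)$-block of $S$ differs from $H$ by $\mathcal{O}(T+\eps^2)$, and
its other entries differ from those of $I$ by $\mathcal{O}(\eps)$.
So $S$ is uniformly positive definite if $T$ and $\eps$ are small.

By the Lax--Milgram lemma, $\Ub\mapsto\Ps(S\Ub)$ is invertible on admissible
fields in $L^2$.
Its inverse is also uniformly bounded in $H^3$.
Indeed, if $\Ps(S\Ub)=\fb$, then $\Ub=S^{-1}(\fb-\gb\phi)$, where $\phi$
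solves an elliptic conormal problem with coefficient $S^{-1}\in C^3$.

We look for $\gb p=\gb p^*+\Gb$.
For any vector field $\Gb$ with $|\Gb|_3\le\eta$, define the admissible field
$\Uy$, and then $\Ny$, by
\begin{equation}\label{q:Udef}\begin{aligned}
   &\Ps(S\,\Uy)+\Ps(\Uy\cdot\gb\Qs\Gb)
	=\Ps\bigl(\Js\Qs\Gb-\Rb-\ub^*\cdot\gb\Qs\Gb\bigr),\\
   &\Ny := \Js\Qs\Gb-\Rb-S\,\Uy.
\end{aligned}\end{equation}
By \eqref{q:comm}, the second term on the left is an operator on $\Uy$ of
norm at most $c\eta$ in $H^3$; the same is plainly true in $L^2$.
For small $\eta$, $\Uy$ is thus well defined, with
\begin{equation}\label{q:Ubd}
   |\Uy|_3\le c\,(|\Gb|_3+|\Rb|_3).
\end{equation}
Subtracting the equations for two fields $\Gb$ and using the last inequality
in \eqref{q:comm} shows that $\Uy$ is Lipschitz in $L^2$.

So Lemma~\ref{t:transport} applies with $\lambda=1$, $X=\Gb$ and $\Gb(0)=0$.
With $\ub:=\ub^*+\Uy$, we obtain a solution of
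\begin{equation}\label{q:Geq}
   \dy_t\Gb+\ub\cdot\gb\Gb+S\,\Uy=\Js\Qs\Gb-\Rb.
\end{equation}
Applying $\Ps$ and using \eqref{q:Udef} gives
$\dy_t\Ps\Gb+\Ps(\ub\cdot\gb\Ps\Gb)=0$.
Hence $\Ps\Gb=0$, and $\Gb$ is a gradient.
Adding \eqref{q:Geq} to $\dy_t\gb p^*+S\ub^*=\Js\gb p^*+\Rb$ now gives
\eqref{q:sge1}.

After reducing $T$ as before, $\Gb$ and $\Uy$ are exponentially small in
$H^3$ on $[0,T/\eps]$.
In particular $I+\gb^2p=S+\gb\Gb$ is positive definite.
In the original variables, \eqref{q:approx} shows that both $W^{\rm sg}$ and
$W$ are within $c\,\eps^2$ of $W^0$ in $H^3$.
This is \eqref{q:sgbd}, and Theorem~\ref{t:front} is proved.


\section{Proof of Theorem~\ref{t:large}}\label{s:large}

Let $\lambda:=\sqrt\eps$.
In regime (L), each power of $\eps$ costs two derivatives, so we can only
truncate at $N\sim1/\lambda$, and the residual is of order
$\exp(-c/\lambda)$.
The growth $\exp(ct/\eps)$ allowed in \S\ref{s:gron} is then too large, and
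we use the stable stratification to reduce it to $\exp(ct/\lambda)$.

\subsection{Construction of the Slow Flow}

We work in Eulerian variables, using the spaces $\By^j$ with $d=3$ and with
$\sigma$ so small that $p_0$ belongs to all of them for the parameter
$2\sigma$.
Let $\nu=1$ for the BEs and $\nu=0$ for the SGEs.
Both systems can be written as
\begin{equation}\label{q:lforced}\begin{aligned}
   &\vb=\sgb p+\rb,\qquad \mb=\sgb p+\nu\rb,\qquad p_z=-\rho-r_3,\\
   &w=-\int_0^z\gb_2\cdot\rb\;{\rm d}z',\qquad D\rho=w,
\end{aligned}\end{equation}
where $r=(\rb,r_3)$ should equal $(\eps(D\mb)^\perp,\nu\eps^2Dw)$.

Let $r\in\By^2$ be given and real, with $\|r\|_2\le1$, $\rb$ even and $r_3$
odd in $z$, and $\bar\rb$ divergence-free with zero mean.
As unknowns we take $\rho\in\By^2$, odd in $z$, and $\bar\mb\in\By^1$,
divergence-free with zero mean.
They determine $p$ through $p_z=-\rho-r_3$ and
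$\sgb\bar p=\bar\mb-\nu\bar\rb$.
Then \eqref{q:lforced} gives $\ub$ and $\mb$ in $\By^1$, as bounded linear
functions of $(\rho,\bar\mb,r)$.
With $\Ps_2$ the projection onto divergence-free fields on $\Tor^2$, we solve
\begin{equation}\label{q:lck}
   \rho=-\dy_zp_0+\dy_t^{-1}(w-\ub\cdot\gb\rho),\qquad
   \bar\mb=\sgb\bar p_0-\dy_t^{-1}\Ps_2\,\overline{\ub\cdot\gb\mb}.
\end{equation}
The two integrands are bounded polynomial maps into $\By^1$ and $\By^0$,
respectively.
By Lemma~\ref{t:alg}(ii), for small $\tau$ this is a contraction of the unit
ball about the data in $\By^2\times\By^1$, and the solution is Lipschitz in
$r$.
For $r=0$, taking the curl of the second equation shows that we have a
solution $W^0$ of \eqref{q:ls}.
As in \eqref{q:extra}, we fix $\tau$ so that $W^0$ lies in every $\By^j$.

We next solve
\begin{equation}
   r=\Theta(r):=\bigl(\eps\,\Pi(D\mb)^\perp,\ \nu\eps^2\,\Pi Dw\bigr).
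\end{equation}
By \eqref{q:lck},
$\overline{D\mb}=(1-\Ps_2)\overline{\ub\cdot\gb\mb}$ is a gradient, so
$\Theta(r)$ satisfies the conditions that we imposed on $r$.
Since $D\mb$ and $Dw$ are bounded Lipschitz functions of $r$ in $\By^0$, the
size and the Lipschitz constant of $\Theta$ in $\By^2$ are at most
$c\,\eps N^2$.
Taking $N=c_0/\lambda$ with $c_0$ small, we obtain a fixed point with
$\|r\|_2\le2\,\|\Theta(0)\|_2\le c\,\eps$.

The resulting flow $W^*$ satisfies the density equation and
$\gb\cdot\ub^*=0$ exactly.
In the momentum equations it leaves the residual
$\Rb=(1-\Pi)(\eps D\mb,\nu\eps^2Dw)$.
With $\gamma:=c_0\sigma/4$, Lemma~\ref{t:alg}(iii) gives, for
$0\le t\le\tau/2$,
\begin{equation}\label{q:lapprox}
   |W^*|_{C^4}^{}+|\gb p^*|_{C^4}^{}\le c,\qquad
   |\Rb|_{C^4}^{}\le c\,\e^{-2\gamma/\lambda},\qquad
   |W^*-W^0|_{C^4}^{}\le c\,\eps.
\end{equation}
The second bound in \eqref{q:slow} follows from Cauchy's inequality as
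before.
When $\nu=0$ we have $r_3=0$ and $\sgb\bar p=\bar\mb$, so the initial
pressure is $p_0$.

\subsection{Long-time Error Bounds}

We pass again to the stretched variables, in which the time interval is
$[0,T/\lambda^2]$.
The velocity, and each horizontal or time derivative, gains a factor of at
least $\lambda$, so
\begin{equation}\label{q:lsmall}
   |\ub^*|_{C^4}^{}+|\gb_2\rho^*|_{C^3}^{}+|\dy_t\rho^*|_{C^3}^{}
	+|\gb_2\gb p^*|_{C^3}^{}\le c\,\lambda.
\end{equation}
If $T$ and $\eps$ are small, $n^*:=1-\rho^*_z$ is bounded below by a positive
constant.

\medskip\noindent{\em The BEs.}
By classical theory, the BEs have a unique local solution in $H^3$, which
continues for as long as its $H^3$ norm stays bounded.
The difference $X=(\Ub,\vartheta)=W-W^*$ satisfies
\begin{equation}\begin{aligned}
   &\dy_t\Ub+(\ub^*+\Ub)\cdot\gb\Ub+\Ub\cdot\gb\ub^*+\Js\Ub
	+\vartheta\,\eb_3+\gb(p-p^*)=-\Rb,\\
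   &\dy_t\vartheta+(\ub^*+\Ub)\cdot\gb\vartheta
	+(U_1,U_2)\cdot\gb_2\rho^*-n^*U_3=0.
\end{aligned}\end{equation}
We use the weighted energy
\begin{equation}
   \Ey^2 := \sum_{|\alpha|\le3}\lambda^{2|\alpha|}\int
	\Bigl(|\dy^\alpha\Ub|^2+\frac{|\dy^\alpha\vartheta|^2}{n^*}\Bigr),
\end{equation}
for which $\Ey\le c\,|X|_3\le c\,\lambda^{-3}\Ey$.
The pressure and Coriolis terms contribute nothing to its derivative.
The terms $\vartheta\eb_3$ and $n^*U_3$ cancel up to the commutator
$[\dy^\alpha,n^*]U_3$.
This contains at most $|\alpha|-1$ derivatives of $U_3$, so
$\lambda^{|\alpha|}\,|[\dy^\alpha,n^*]U_3|_0\le c\lambda\Ey$.
Every other linear term, including the one with
$(\dy_t+\ub^*\cdot\gb)(1/n^*)$, has a coefficient controlled by
\eqref{q:lsmall}.
The cubic terms are bounded by $c\,|X|_3^3$.
Altogether,
\begin{equation}
   \ddt{\Ey}\le c\lambda\,\Ey+c\lambda^{-9}\Ey^2+c\,|\Rb|_3.
\end{equation}
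As long as $\Ey\le\lambda^{10}$, it follows that
\begin{equation}
   \Ey(t)\le\bigl(\Ey(0)+\lambda^{-1}{\textstyle\sup_t}|\Rb|_3\bigr)\,
	\e^{c_2\lambda t}.
\end{equation}
The bracket is at most $c\,\e^{-2\gamma/\lambda}$ times a power of
$1/\lambda$.
If $c_2T\le\gamma/2$, the exponential is at most $\e^{\gamma/(2\lambda)}$.
For small $\eps$, the condition $\Ey\le\lambda^{10}$ therefore persists up to
time $T/\lambda^2$, and (i) follows.

\medskip\noindent{\em The SGEs.}
Now $S=I+\gb^2p^*$ equals ${\rm diag}(1,1,n^*)+\mathcal{O}(\lambda)$, so it
is uniformly positive definite.
We define $\Uy$ and $\Ny$ by \eqref{q:Udef}, with $\eta=\lambda$.
By \eqref{q:Ubd}, $|\Uy|_3\le c\lambda$.
In the periodic box, $\Js\Qs\Gb$ is admissible.
Writing $\Uy=\Js\Qs\Gb+\Uy'$, we find from \eqref{q:Udef} that
\begin{equation}\begin{aligned}
   &\Ps(S\,\Uy')=\Ps\bigl((I-S)\Js\Qs\Gb-\Rb-(\ub^*+\Uy)\cdot\gb\Qs\Gb\bigr),\\
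   &\Ny=(I-S)\Js\Qs\Gb-\Rb-S\,\Uy'.
\end{aligned}\end{equation}
The range of $\Js$ is horizontal, so $|(I-S)\Js|_{C^3}\le c\lambda$ by
\eqref{q:lsmall}.
With \eqref{q:comm}, this gives
\begin{equation}
   |\Uy'|_3+|\Ny|_3\le c\,(\lambda|\Gb|_3+|\Rb|_3).
\end{equation}
Thus \eqref{q:UN} holds with $R=\lambda^{-1}\sup_t|\Rb|_3$.
For $c_1T\le\gamma/2$, Lemma~\ref{t:transport} gives an exponentially small
$\Gb$ on $[0,T/\lambda^2]$ with $\Gb(0)=0$.
As in \S\ref{s:gron}, this yields a solution of the SGEs obeying the
convexity principle, and (ii) follows from \eqref{q:lapprox}.


\section{Proof of Proposition~\ref{t:sharp}}\label{s:sharp}

Since $2\pi/10<1$, the matrix $H$ is positive definite.
The data do not depend on $y$, so $\vfi=0$ and $r=0$ solve \eqref{q:ck} and
\eqref{q:fix}.
Hence $W^*=W^0$ is the steady flow $\ub^0=(0,v_0,0)$, $\rho=0$.

We use the stretched variables and consider flows that are independent of
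$z$ and $2\pi$-periodic in $y$, with $w=\rho=0$.
They fit in the channel because $1/\eps$ is an integer.
For such flows $\Js\ub$ is a gradient, and \eqref{q:be1} reduces to the
two-dimensional Euler equations on $(0,1)\times\Tor$.

Let $\Ly$ be the linearisation of these equations about $\ub^0$.
Acting on the vorticity of the Fourier mode $\e^{\im ky}$, it is
multiplication by $-\im kv_0$ plus an operator that is compact on every
$H^s(0,1)$.
Off the imaginary axis, its spectrum on each mode therefore consists of
eigenvalues with smooth eigenfunctions.
Let $\Lambda$ be the supremum of their real parts over all $k$; the energy
identity gives $\Lambda\le\max|v_0'|$.

We use the following result \cite{lin:03}: if $-v_0''/v_0$ is bounded and
positive, and the lowest Dirichlet eigenvalue $-k_*^2$ of
$-\dy_x^2+v_0''/v_0$ is negative, then every wavenumber in $(0,k_*)$ is
unstable.
Here $k_*^2=3\pi^2$, so $k=1$ is unstable and $\Lambda>0$.
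Choose an eigenvalue $\zeta$ with $\gamma_1:={\rm Re}\,\zeta>\Lambda/2$, let
$\ub_{10}$ be an eigenfunction, and let $\ub_{01}$ be its complex conjugate.
For an integer $n\ge2$, define
\begin{equation}\begin{aligned}
   &\ub^{\rm app} := \ub^0+\sum_{1\le i+j\le n}
	\e^{(i\zeta+j\bar\zeta)t}\,\ub_{ij},\\
   &(i\zeta+j\bar\zeta-\Ly)\,\ub_{ij}
	=-\sum\Ps(\ub_{i'j'}\cdot\gb\ub_{i-i',j-j'})\qquad(i+j\ge2),
\end{aligned}\end{equation}
where $\bar\zeta$ is the conjugate of $\zeta$ and the last sum is over pairs
of nonzero indices.
Each $\ub_{ij}$ consists of a single Fourier mode, and it is well defined and
smooth because $(i+j)\gamma_1>\Lambda$.
For $t\le0$, the real field $\ub^{\rm app}$ solves the Euler equations up to
a residual bounded in $H^3$ by $c_n\e^{(n+1)\gamma_1t}$.

Let $\ub$ be the exact solution equal to $\ub^{\rm app}$ at a time $t_0$, and
let $\Ub=\ub-\ub^{\rm app}$.
As long as $|\ub^{\rm app}-\ub^0|_{C^4}\le1$ and $|\Ub|_3\le1$, the estimates
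of \S\ref{s:gron} give
\begin{equation}
   \ddt{}|\Ub|_3\le c_3\,|\Ub|_3+c_n\e^{(n+1)\gamma_1t},
\end{equation}
with $c_3$ independent of $n$.
Fix $n$ with $(n+1)\gamma_1>c_3$.
Then $|\Ub(t)|_3\le c\,\e^{(n+1)\gamma_1t}$ for $t_0\le t\le t_1$, provided
that $t_1$ is sufficiently negative; neither $c$ nor $t_1$ depends on $t_0$.
The $y$-component of $\ub_{10}$ is not identically zero, since $\ub_{10}$ is
admissible and nonzero.
Decreasing $t_1$ if necessary, we obtain
\begin{equation}
   |v(t_1)-v_0|_0\ge c\,\e^{\gamma_1t_1}-c'\e^{2\gamma_1t_1}>0,
   \qquad
   |\ub(t_0)-\ub^0|_3\le c\,\e^{\gamma_1t_0}.
\end{equation}
Finally, we take $t_0=t_1-T/\eps$ as the origin of time and return to the
original variables.
The first bound changes by a fixed factor and the second by a factor of at
most $c\,\eps^{-4}$, which proves the proposition.


\end{document}
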